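# Homotheties and independence of $\ell$ for abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an abelian variety over a finitely generated field of characteristic $0$. We prove Lang's conjecture that the image of Galois on the torsion of $A$ contains an open subgroup of the homotheties. We also prove that, over a number field, the connected $\ell$-adic monodromy groups of $A$ are inner forms of a single reductive $\mathbb Q$-group, with no exceptional primes. The proofs combine a $p$-adic transcendence argument on Hecke orbits with a reciprocity law for Frobenius elements.

## Introduction

We prove two theorems about the Galois action on the torsion points of an abelian variety. Both are predicted by the Mumford–Tate conjecture, and we obtain them without assuming it.

Let $A\neq0$ be an abelian variety over a finitely generated extension $k$ of $\mathbb Q$. Write
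$$\rho=(\rho_\ell)\colon \operatorname{Gal}(\bar k/k)\longrightarrow\prod_\ell \operatorname{GL}(T_\ell A)$$
for the action on the Tate modules, and $G_\ell$ for the identity component of the Zariski closure of $\operatorname{Im}(\rho_\ell)$ in $\operatorname{GL}(V_\ell A)$. The first theorem is the conjecture that arose from Lang's 1965 work on the Manin–Mumford problem [La].

**Theorem A.** *The image of $\rho$ contains an open subgroup of $\hat{\mathbb Z}^*\cdot\mathrm{id}$. In particular, $\operatorname{Im}(\rho_\ell)$ contains $\mathbb Z_\ell^*\cdot\mathrm{id}$ for almost all $\ell$.*

Bogomolov [Bo] showed that $\operatorname{Im}(\rho_\ell)$ contains an open subgroup of $\mathbb Z_\ell^*$, and Serre [Se1] that it contains the $c$-th powers, for some $c$ independent of $\ell$. For large $\ell$ one can take $c=\operatorname{lcm}(1,\dots,2\dim A)$; see [GM]. Wintenberger [Wi] proved the conjecture in special cases, which include $\dim A\le4$ and all $A$ satisfying the Mumford–Tate conjecture. Under the latter hypothesis, Cadoret and Moonen [CM] proved Serre's integral and adelic refinements.

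**Theorem B.** *Suppose $k$ is a number field. There exist a quasi-split connected reductive group $G$ over $\mathbb Q$ and a representation $U$ of $G_{\bar{\mathbb Q}}$ such that, for every prime number $\ell$:*

*(i) the group $G_\ell$ is an inner form of $G_{\mathbb Q_\ell}$;*

*(ii) the pairs $(G_\ell,V_\ell A)$ and $(G,U)$ become isomorphic over $\bar{\mathbb Q}_\ell$.*

*For almost all $\ell$ we have $G_\ell\cong G_{\mathbb Q_\ell}$.*

Serre [Se1] proved that the formal character of $G_\ell$ is independent of $\ell$. Larsen and Pink [LP2] obtained finer information on a set of primes of density $1$. Pink ([Pi], Thm. 5.13) constructed a common $\mathbb Q$-form on such a set when $\operatorname{End}(A_{\bar k})=\mathbb Z$, and Hui [Hu1], [Hu2] constructed common forms under hypotheses on the root system or on ordinary reduction. Theorem B does not assert that $G$ is a form of the Mumford–Tate group.

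For large $\ell$, Theorem A is a question about the quotient of $G_\ell(\mathbb Q_\ell)$ by the image of the simply connected cover of the derived group. If the Mumford–Tate conjecture holds, the Galois image in this quotient is governed by the reciprocity law of a Shimura variety; this is the technique of [CM], Section 3. We prove an unconditional substitute for that law, Theorem 5.3, by a Kummer-theoretic method due to Corrales-Rodrigáñez and Schoof [CS] and Khare [Kh]. For this, the coroot lattice of $G_\ell$ must be independent of $\ell$, and a set of primes of density $1$ is not enough.

Frobenius eigenvalues alone do not give this independence. The spin representation of $\mathrm B_{a+b}$ has the same formal character as the tensor product of the spin representations of $\mathrm B_a$ and $\mathrm B_b$ (cf. [LP1]). We remove the ambiguity by showing that $G_\ell$ has simple image in every geometrically simple factor of the adjoint Mumford–Tate group. If this failed, one factor of the image would define a Galois-stable set of Hecke translates of a power of $A$, all carrying an extra endomorphism modulo a fixed prime. These points would be Zariski dense in a Shimura variety, yet lie on a $p$-adic analytic subspace of smaller dimension. Their heights are too small for this to happen.

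Section 1 collects known facts and two auxiliary lemmas. Section 2 proves a zero estimate, which is used in Section 3 to prove the main technical result, Theorem 3.1. Theorem B is deduced in Section 4. Section 5 establishes the reciprocity law, and Section 6 completes the proof of Theorem A.

## 1. Monodromy groups and Frobenius tori

**1.1** From now on $k\subset\bar{\mathbb Q}\subset\mathbb C$ is a number field and $\Gamma_k=\operatorname{Gal}(\bar{\mathbb Q}/k)$. Put $V=H_1(A(\mathbb C),\mathbb Q)$ and $V_\ell=V\otimes\mathbb Q_\ell$, and let $M\subset\operatorname{GL}(V)$ be the Mumford–Tate group. After a finite extension, we always assume that $k$ is totally imaginary, that $A$ is semistable, and that $\operatorname{Im}(\rho_\ell)\subset G_\ell(\mathbb Q_\ell)$ for all $\ell$ ([Se1], [LP3]). Let $\mathscr G_\ell$ be the closure of $G_\ell$ in the $\mathbb Z_\ell$-group $\operatorname{GL}(T_\ell A)$. We use the following results.

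(a) The group $G_\ell$ is reductive and contained in $M_{\mathbb Q_\ell}$, and both groups have commutant $\operatorname{End}(A)\otimes\mathbb Q_\ell$. It contains the homotheties, and $\operatorname{Im}(\rho_\ell)$ is open in $G_\ell(\mathbb Q_\ell)$. ([Fa], [De2], [Bo].)

(b) Every non-trivial irreducible representation of a simple ideal of $\operatorname{Lie}(G_\ell)\otimes\bar{\mathbb Q}_\ell$ that occurs in $V_\ell\otimes\bar{\mathbb Q}_\ell$ is minuscule. ([Pi], Cor. 5.11.)

(c) The rank of $G_\ell$ is independent of $\ell$. For a set of good primes of $k$ of density $1$, the Frobenius eigenvalues generate a free abelian subgroup of $\bar{\mathbb Q}^*$ of this rank. ([Se1]; [LP3], Thm. 1.2.)

(d) For large $\ell$, the group scheme $\mathscr G_\ell$ is reductive, and $[\mathscr G_\ell(\mathbb Z_\ell):\operatorname{Im}(\rho_\ell)]\le N_0$ for an integer $N_0$ independent of $\ell$. ([Wi]; [Zy], Theorem 1.2.)

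Let $\mathscr P$ be the set of primes $u$ as in (c) with $k_u=\mathbb Q_p$ for an odd $p$. It has density $1$.

**1.2** A *simple factor* of $M$ means a simple ideal $\mathfrak m$ of $\operatorname{Lie}(M)_{\bar{\mathbb Q}}$. A *constituent* is an irreducible $M$-submodule $W\subset V_{\bar{\mathbb Q}}$. It is the image of a primitive idempotent $\varepsilon\in\operatorname{End}(A)\otimes\bar{\mathbb Q}$. We call $W$ *pure for $\mathfrak m$* if $\mathfrak m$ acts non-trivially on $W$ and the other simple factors act trivially. We call $A$ *saturated* if every simple factor has a pure constituent.

**1.3** Let $u\in\mathscr P$ lie over $p$, and fix an isomorphism $\mathbb C\cong\bar{\mathbb Q}_p$ that induces $u$ on $k$. Let $\pi$ be the Frobenius endomorphism of the reduction $A_u$. It generates a Zariski dense subgroup of a $\mathbb Q$-torus $T\subset\mathbb Q[\pi]^*$. The character group $X$ of $T$ is the group generated by the eigenvalues of $\pi$; we write it additively.

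Let $\nu\in X$ be the multiplier character, so that $\nu(\pi)=p$, and let $w\in X_*(T)$ be the cocharacter of homotheties. Every complex conjugation $\iota$ sends an eigenvalue $\alpha$ to $p/\alpha$. Hence
$$\xi+\iota\xi=\langle\nu,\xi\rangle\, w\qquad\text{for }\xi\in X_*(T).\tag{1.3.1}$$

For $\ell\ne p$, the torus $T_{\mathbb Q_\ell}$ is a maximal torus of $G_\ell$, by 1.1(c). At $p$ we use the group $G_{\rm cr}\subset\operatorname{GL}(D_{\rm cris}(V_p))$ of tensor automorphisms of the fibre functor $D_{\rm cris}$ on $\operatorname{Rep}(G_p)$. It is an inner form of $G_p$. Over $\bar{\mathbb Q}_p$, the pairs $(G_{\rm cr},D_{\rm cris}(V_p))$ and $(G_p,V_p)$ are isomorphic, compatibly with $\operatorname{End}(A)$. The group $G_{\rm cr}$ contains the crystalline Frobenius, so $T_{\mathbb Q_p}$ is a maximal torus in it.

We identify $D_{\rm cris}(V_p)\otimes\bar{\mathbb Q}_p$ with $V_{\mathbb C}$ through de Rham homology. The Hodge filtration is then defined by a cocharacter of $G_{\rm cr,\mathbb C}$. Moreover $G_{\rm cr,\mathbb C}\subset M_{\mathbb C}$, because the $p$-adic comparison isomorphism respects Hodge classes on abelian varieties [Bl].

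A *realization* $r$ is either an embedding $\lambda\colon\bar{\mathbb Q}\to\bar{\mathbb Q}_\ell$ with $\ell\neq p$, or an embedding $\sigma\colon\bar{\mathbb Q}\to\mathbb C$. We put $(G_r,V_r)=(G_\ell,V_\ell)\otimes\bar{\mathbb Q}_\ell$ in the first case, and $(G_r,V_r)=(G_{\rm cr,\mathbb C},V_{\mathbb C})$ in the second. The embedding identifies the roots of $G_r$ with a subset $\Phi_r\subset X$. Extension of scalars along $r$ gives $\mathfrak m_r$ and $W_r=r(\varepsilon)V_r$. The weights of $T$ on $W_r$ do not depend on $r$, since an endomorphism of $A_u$ has the same trace in all realizations.

Let $\mathfrak a(\mathfrak m,r)$ be the image of $\operatorname{Lie}(G_r)$ in $\mathfrak m_r$. By 1.1(a) it is semisimple, and it acts irreducibly on $W_r$ if $W$ is pure for $\mathfrak m$. For $r=\lambda$, its definition does not involve $u$ and makes sense for every $\ell$.

The next lemma is a variant of [De1], 2.3.10. Such constructions were applied to $\ell$-adic monodromy by Vasiu [Va].

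**1.4 Lemma.** *Let $\mathfrak m$ be a simple factor and $W\subset V_{\bar{\mathbb Q}}$ a non-trivial irreducible $\mathfrak m$-submodule. There is an abelian variety $A^\sharp$ over $\bar{\mathbb Q}$ with the following properties, where $M^\sharp$ is the Mumford–Tate group of $A\times A^\sharp$.*

*(i) The map $M^\sharp\to M$ is an isomorphism on adjoint groups.*

*(ii) $A^\sharp$ has constituents $W_1,W_2$, pure for $\mathfrak m$, that are isomorphic to $W,W^\vee$ as $\mathfrak m$-modules.*

*(iii) Suppose that on every Galois conjugate of $W$, the semisimple component of the Hodge cocharacter is zero or has weights $\pm\frac12$. Then the centre of $\operatorname{Lie}(M^\sharp)$ acts on $W_1$ and $W_2$ by the same character.*

*Proof.* Let $\mathfrak s$ be the $\mathbb Q$-simple ideal of $\operatorname{Lie}(M)$ that has $\mathfrak m$ as a factor. Let $\mu_{\mathfrak s}\in\mathfrak s_{\mathbb C}$ be the component of the derivative of the Hodge cocharacter. Take an irreducible rational representation $U$ of $\mathfrak s$ containing $W$. The isotypic components of $U_{\mathbb C}$ correspond to the conjugates $W_\kappa$ of $W$, and are indexed by the embeddings $\kappa$ of the centre $E_0$ of $\operatorname{End}_{\mathfrak s}(U)$. As $\mathfrak s_{\mathbb R}$ is an inner form of its compact form, $W_{\bar\kappa}\cong W_\kappa^\vee$, and $E_0$ is totally real or CM.

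Each $W_\kappa$ occurs in $V_{\mathbb C}$. So on it $\mu_{\mathfrak s}$ is either zero or has two rational eigenvalues $a_\kappa,a_\kappa-1$, with $a_{\bar\kappa}=1-a_\kappa$. The components of $U\otimes\mathbb Q(i)$ over $\mathbb C$ are indexed by pairs $(\kappa,\pm)$. Define $z(\kappa,+)=1$ and $z(\kappa,-)=0$ in the first case, and $z(\kappa,\pm)=1-a_\kappa$ in the second. The operator $\mu^\sharp=\mu_{\mathfrak s}+z$ has eigenvalues $0,1$ and satisfies $\mu^\sharp+\bar\mu^\sharp=1$. It therefore defines a Hodge structure of type $(-1,0)+(0,-1)$ on $U\otimes\mathbb Q(i)$.

We have $z\in\operatorname{Lie}(T')_{\mathbb C}$, where $T'$ is the torus of elements $t\in(E_0\otimes\mathbb Q(i))^*$ with $t\bar t$ scalar. This torus is compact modulo scalars, and the Weil operator induces a Cartan involution on $\mathfrak s$. So the Hodge structure is polarizable ([De1], 1.1.18) and defines a complex abelian variety $A^\sharp$.

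The algebra $\operatorname{Lie}(M^\sharp)$ embeds in $\operatorname{Lie}(M)\oplus\operatorname{Lie}(T')$ and surjects onto the first summand. This gives (i). The map from the Shimura variety of $M^\sharp$ to that of $M$ is thus quasi-finite. Since it is defined over $\bar{\mathbb Q}$, so is $A^\sharp$.

For (ii), take $W_1$ and $W_2$ in the components $(\kappa,+)$ and $(\bar\kappa,+)$, where $W=W_\kappa$. In case (iii) we have $z(\kappa,\pm)=z(\bar\kappa,\pm)$ for all $\kappa$. We may then replace $E_0$ by its maximal totally real subfield in the definition of $T'$, and the assertion follows. ∎

Applying the lemma to each simple factor, we see that, over a finite extension of $k$, the variety $A$ is a factor of a saturated abelian variety with the same adjoint Mumford–Tate group.

**1.5 Lemma.** *Let $W$ be pure for $\mathfrak m$. There are no realizations $r,r'$ such that $\mathfrak a(\mathfrak m,r)$ preserves a non-zero symmetric form on $W_r$ and $\mathfrak a(\mathfrak m,r')$ preserves a non-zero alternating form on $W_{r'}$.*

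*Proof.* Both algebras act irreducibly. By Schur's lemma, it suffices to show that if $W_r$ is self-dual under $\mathfrak a(\mathfrak m,r)$, then $W$ is self-dual under $\mathfrak m$. By 1.3 we may take $r=\lambda$, provided we allow $\ell=p$.

For each $\tau\colon k\to\bar{\mathbb Q}_\ell$, the Hodge–Tate cocharacter takes values in $G_\ell\otimes\mathbb C_\ell$. By self-duality, it is either scalar on $W_\lambda$ or has two weights of equal multiplicity. As $\tau$ varies, these multiplicities run through the Hodge numbers of all conjugates of $W$, since both are computed from the rank of $\varepsilon$ on $\operatorname{Lie}(A)$. So 1.4(iii) applies.

The modules $W_{1,\lambda}$ and $W_{2,\lambda}$ are then isomorphic under the $\ell$-adic monodromy algebra of $A\times A^\sharp$. By 1.1(a) they are isomorphic under $M^\sharp$. Hence $W\cong W^\vee$ under $\mathfrak m$. ∎

## 2. A zero estimate for Hecke orbits

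In this section and the next, $c$ and $C$ denote positive constants that depend only on the fixed data and may change from line to line.

**2.1 Lemma.** *Let $L_1$ be a totally real number field with a given finite place. There is a totally real quadratic extension $L/L_1$, split at that place, such that every proper subfield of $L$ is contained in $L_1$.*

*Proof.* Let $\tilde L_1$ be the Galois closure of $L_1$, and choose a large prime number that splits completely in it. Choose a totally positive $a\in L_1$ that is a square at the given place, has valuation $1$ at one prime above the chosen prime number, and is a unit at the other primes above it. Comparing valuations shows that, for each embedding $\sigma\ne\mathrm{id}$ of $L_1$, neither $\sigma(a)$ nor $\sigma(a)/a$ is a square in $\tilde L_1$.

Put $L=L_1(\sqrt a)$. If a proper subfield $L'$ is not contained in $L_1$, then $L=L_1L'$. An embedding $\sigma\neq\mathrm{id}$ of $L$ over $L'$ is non-trivial on $L_1$ and has image in $\tilde L_1(\sqrt a)$. Then $\sigma(a)$ is a square in $\tilde L_1(\sqrt a)$, a contradiction. ∎

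**2.2** Assume that $A$ is principally polarized. Fix a simple factor $\mathfrak m$ and an embedding $\lambda\colon\bar{\mathbb Q}\to\bar{\mathbb Q}_\ell$. Write $\mathfrak m=\mathfrak s\otimes_F\bar{\mathbb Q}$, where $\mathfrak s$ is a $\mathbb Q$-simple ideal of $\operatorname{Lie}(M)$, absolutely simple over a totally real field $F\subset\bar{\mathbb Q}$. Let $F\subset L_1\subset L$ be as in 2.1, for the place induced by $\lambda$. Let $S$ be the simply connected $L$-group with Lie algebra $\mathfrak s\otimes_FL$, and put
$$\mathbf S=\operatorname{Res}_{L/\mathbb Q}S,\qquad \mathcal S=S(L_\lambda).$$
We assume that $\mathcal S$ is non-compact.

The sum of four copies of the trace form of $L$ is rationally equivalent to a sum of squares. So $L$ acts by Rosati-symmetric quasi-endomorphisms on the principally polarized variety $A'=A^{4[L:\mathbb Q]}$, whose homology is $V'=(V\otimes L)^4$. The group $\mathbf S$ acts symplectically on $V'$, and this action is normalized by $M$.

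Let $o$ be the Hodge structure of $A'$. The orbit $\mathcal D=\mathbf S(\mathbb R)\cdot o$ is a Hermitian symmetric subdomain of Siegel space. Since $M$ is a Mumford–Tate group, the Hodge cocharacter projects non-trivially to $\mathfrak s$. Hence $d=\dim\mathcal D\ge[L:F]\ge2$.

Choose an odd prime $q\ne\ell$. Choose a compact open subgroup of the finite adelic points of $S$ away from $\lambda$ that preserves the full Tate module of $A'$ and fixes $A'[q]$. Take it so small that its intersection $\Delta$ with $S(L)$ is neat. By strong approximation, $\Delta$ is dense in $\mathcal S$, and also dense in $\mathbf S(\mathbb R)$.

For $g\in\mathcal S$, let $\|g\|$ be the operator norm with respect to $T_\ell A'$, and put $K_0=\{g:\|g\|=1\}$. For a compact open $K\subset\mathcal S$, put $Y_K=(\Delta\cap K)\backslash\mathcal D$, and write $Y=Y_{K_0}$.

Let $\mathscr A$ be the Siegel moduli scheme of genus $\dim A'$ and level $q$ over $\mathbb Z[1/q,\zeta_q]$. A power $\mathscr L$ of the Hodge line bundle embeds its minimal compactification in some $\mathbb P^m$ ([FC], V.2). The map $Y\to\mathscr A_{\mathbb C}$ is finite and extends to the Baily–Borel compactification $\bar Y$. We measure degrees in every $Y_K$ with $\mathscr L$, an ample $\mathbb Q$-line bundle on $\bar Y_K$.

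For $g\in\mathcal S$, choose $\delta\in\Delta\cap gK_0$, and let $y_g\in Y$ be the image of $\delta^{-1}o$. The corresponding abelian variety $A'_g$ is obtained from $A'$ by replacing $T_\ell A'$ with $g\,T_\ell A'$.

By a *subvariety* of $\mathcal D$ we mean an irreducible component of the inverse image of an irreducible closed subvariety of some $Y_K$. The group $\Delta$ permutes the subvarieties.

**2.3 Lemma.** *Let $Z\subsetneq\mathcal D$ be a subvariety that meets $\Delta\cdot o$. Then its stabilizer $\Delta_Z\subset\Delta$ is bounded in $\mathcal S$.*

*Proof.* We may assume $o\in Z$. If $Z=\{o\}$, then $\Delta_Z$ commutes with $M$ on $V'$, so it is central in $S$ and finite.

Suppose $\dim Z>0$. The group $\Pi=\Delta_Z\cap K_0$ is the monodromy group of a desingularization of the image of $Z$ in $Y$. It is infinite, since the period map is not constant. Let $\mathfrak n\ne0$ be the Lie algebra of its Zariski closure in $\mathbf S$. Connected monodromy is normal in the generic Mumford–Tate group ([An], Thm. 1), so $M$ normalizes $\mathfrak n$. Hence $\mathfrak n=\mathfrak s\otimes_FL'$ for an $F$-subspace $L'\subset L$. As $\mathfrak n$ is a subalgebra, $L'$ is a field. The group $\Delta_Z$ commensurates $\Pi$, so it normalizes $\mathfrak n$.

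If $L'\ne L$, then $L'\subset L_1$. In an $F$-basis of $\mathfrak s$, the matrices $\operatorname{Ad}(\delta)$ for $\delta\in\Delta_Z$ then have entries in $L_1$. By the definition of $\Delta$, they are bounded at the place of $L$ conjugate to $\lambda$ over $L_1$. They are therefore bounded at $\lambda$.

If $L'=L$, the Lie algebra of the closure of $\Pi$ in $\mathcal S$ is a non-zero ideal. So the closure of $\Delta_Z$ is open in $\mathcal S$. An unbounded open subgroup of $\mathcal S$ equals $\mathcal S$, by the theorem of Tits [Pr] and the Kneser–Tits property ([PR], Thm. 7.6). If $\Delta_Z$ were unbounded, we would thus have $\Delta=(\Delta\cap K_0)\Delta_Z$. The image of $Z$ in $Y$ would contain the dense image of $\Delta\cdot o$, contradicting $Z\ne\mathcal D$. ∎

The use of degrees of Hecke translates in the next lemma is familiar from the André–Oort problem; cf. [EY].

**2.4 Lemma.** *Let $Z$ be as in 2.3, and let $\delta_1,\dots,\delta_N\in\Delta$ have distinct classes in $\mathcal S/K_0$. The distinct images in $Y$ of the $\delta_i^{-1}Z$ have total degree at least $cN$, with $c$ independent of $Z$.*

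*Proof.* Let $\deg_K$ be the degree of the image of $Z$ in $Y_K$. This image is bimeromorphic to $(\Delta_Z\cap K)\backslash Z$. For $K_1\subset K_2$ it follows that
$$\deg_{K_1}=[\Delta_Z\cap K_2:\Delta_Z\cap K_1]\cdot\deg_{K_2}.$$
By 2.3, $\Delta_Z$ lies in a maximal compact subgroup $K'$. Comparing through $K\cap K'$ gives $\deg_K=[\Delta_Z:\Delta_Z\cap K]\deg_{K'}$ for every $K$.

The maximal compact subgroups of $\mathcal S$ are open and form finitely many $\Delta$-conjugacy classes. Hence one power of $\mathscr L$ is a line bundle on all the $\bar Y_{K'}$, and $\deg_{K'}\ge c$.

The image of $\delta^{-1}Z$ in $Y$ has degree $\deg_{\delta K_0\delta^{-1}}$. This is at least $c$ times the size of the $\Delta_Z$-orbit of $\delta K_0$. Two elements $\delta$ give the same image exactly when their cosets lie in the same orbit. Summing over the orbits proves the lemma. ∎

**2.5 Proposition.** *Let $H\subset\mathcal S$ be a subgroup that contains $\exp(L_\lambda x)$ for some nilpotent $x\ne0$. For $D\ge2$ and any non-zero $f\in H^0(\bar Y,\mathscr L^D)$, there is an $h\in H$ with $\|h\|\le D^C$ and $f(y_h)\ne0$.*

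*Proof.* We use a descending chain of zero loci, as in [MW]. For $t\ge1$ put
$$H(t)=\{h\in H:\|h\|\le t\},\qquad K(t)=\{g\in K_0:\|g-1\|\le t^{-2}\}.$$
Then $[K_0:K(t)]\le Ct^C$, and $K(t)h\subset hK_0$ for $h\in H(t)$. The elements $\exp(ax)$ show that $H(t)$ meets at least $ct^c$ cosets of $K_0$.

Let $Z(t)\subset\mathcal D$ be the common zero locus of the forms $z\mapsto f(\delta^{-1}z)$, for $\delta\in\Delta\cap H(t)K_0$. These forms are sections of $\mathscr L^D$ on $\bar Y_{K(t)}$. By Bézout's inequality, the distinct images in $Y$ of the components of $Z(t)$ have total degree at most $CD^dt^C$.

Let $e(t)\le d-1$ be the largest dimension of a component of $Z(t)$ that meets $\Delta\cdot o$, with $e(t)=-1$ if there is none. This function is non-increasing. Suppose that $e(tt')=e(t)\ge0$, and let $Z$ be a component of $Z(tt')$ that meets $\Delta\cdot o$ and has this dimension.

For $h\in H(t')$ choose $\delta_h\in\Delta\cap hK(t)$. Then $\delta_hH(t)K_0\subset H(tt')K_0$, so $\delta_h^{-1}Z\subset Z(t)$. By the definition of $e(t)$, each $\delta_h^{-1}Z$ is a component of $Z(t)$. Lemma 2.4 now gives $c\,t'^{\,c}\le CD^dt^C$.

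Thus, for a suitable $C$, replacing $t$ by $t(Dt)^C$ strictly lowers $e(t)$ as long as $e(t)\ge0$. Starting from $t=1$, we reach in at most $d$ steps a value $t\le D^C$ with $o\notin Z(t)$. ∎

## 3. Frobenius tori and the Hodge filtration

We fix $u\in\mathscr P$ and use the notation of 1.3.

**3.1 Theorem.** *Let $W$ be pure for $\mathfrak m$, and let $\xi\in X_*(T)$ satisfy $\langle\nu,\xi\rangle=0$. Suppose that, for some $\lambda\colon\bar{\mathbb Q}\to\bar{\mathbb Q}_\ell$ with $\ell\ne p$, the cocharacter $\xi$ centralizes a non-zero ideal $\mathfrak h$ of $\mathfrak a(\mathfrak m,\lambda)$.*

*Let $\sigma\colon\bar{\mathbb Q}\to\mathbb C$ be any embedding, let $\mathrm{Fil}\subset W_\sigma$ be the Hodge filtration, and let $Z_\xi$ be the centralizer of $\xi$ in $\operatorname{GL}(W_\sigma)$. Then $M(\mathbb C)\cdot\mathrm{Fil}$ is contained in the Zariski closure of $Z_\xi\cdot\mathrm{Fil}$.*

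The proof occupies 3.2–3.5. We assume that the conclusion fails for some $\sigma$, and derive a contradiction.

**3.2** Replacing $A$ by $(A\times A^\vee)^4$, we may assume that it is principally polarized. The derivative $d\xi$ lies in $\mathbb Q[\pi]\otimes\bar{\mathbb Q}$ and has coefficients in a CM field. By (1.3.1), complex conjugation changes its sign. After multiplication by a non-zero scalar, it therefore becomes an element $s\in\mathbb Q[\pi]\otimes L_1$, with $L_1\supset F$ totally real.

Totally real fields can have arbitrary finite completions. So we may enlarge $L_1$ until $\mathfrak h$ is defined and split over $L_{1,\lambda}$. Now apply the construction of 2.2, with $q\ne p$.

Let $H\subset\mathcal S$ be generated by the exponentials of the nilpotent $L_\lambda$-rational elements of $\mathfrak h$. It satisfies the hypothesis of 2.5. It is normalized by $\rho_\ell(\Gamma_k)$, because $\mathfrak h$ is an ideal and $G_\ell$ is connected.

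Let $\mathscr R\subset\operatorname{End}(A'_u)\otimes\mathbb Q$ be the algebra generated by $s$ and $\operatorname{End}(A)\otimes\mathrm M_4(L)$. Choose generators $\varphi=(\varphi_1,\dots,\varphi_t)$ of $\mathscr R$ in $\operatorname{End}(A'_u)$. These commute with $H$ on $V'_\ell$. For $s$, this is the hypothesis on $\xi$ at the place $\lambda$; at the other places of $L$ above $\ell$, the group $H$ acts trivially.

Write $a_h\in\mathbb P^m(\bar{\mathbb Q})$ for the moduli point of $A'_h$, and let $O$ be the ring of Witt vectors of $\bar{\mathbb F}_p$. We use dagger affinoids, that is, spectra of quotients of algebras of overconvergent power series [GK].

**3.3 Lemma.** *There exist a dagger affinoid $\mathscr X$ of dimension at most $d-1$ over a finite extension of $O[1/p]$, and functions $x_0,\dots,x_m$ on it with $\max_i|x_i|=1$ everywhere, such that every $a_h$ with $h\in H$ has the form $(x_0(z):\dots:x_m(z))$ for some $z\in\mathscr X(\mathbb C_p)$.*

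*Proof.* As $\ell\ne p$, each $A'_h$ defines an $O$-point of $\mathscr A$. The $\varphi_i$ preserve $h\,T_\ell A'$, so they are endomorphisms of the reduction of $A'_h$. If $\varphi_i^*$ is the Rosati adjoint, the characteristic polynomial of $\varphi_i^*\varphi_i$ does not depend on $h$. This polynomial determines the Hilbert polynomial of the graph of $\varphi_i$. Hence the tuples of endomorphisms with these invariants are parametrized by a scheme that is finite and unramified over $\mathscr A_{\bar{\mathbb F}_p}$.

By the local structure of unramified morphisms, we can stratify this scheme into finitely many smooth affine pieces, each closed in the special fibre of an affine étale $\mathscr A_O$-scheme $U$. We may assume that $U$ maps into a standard chart of $\mathbb P^m_O$; this chart provides the $x_i$. Let $U'$ be the dilatation of $U$ along the stratum ([BLR], 3.2). It is smooth and affine over $O$, and has the same generic fibre as $U$. Its special fibre maps to the stratum, and its $O$-points are the $O$-points of $U$ that reduce into the stratum.

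So the universal abelian scheme carries endomorphisms $\varphi$ over the special fibre of $U'$. Each $A'_h$, together with the endomorphisms of its reduction, comes from an $O$-point of one of these finitely many $U'$.

Let $U^\dagger$ be the dagger affinoid given by the weak completion of $U'$. The relative de Rham homology $\mathscr H$ on $U^\dagger$ is an overconvergent $F$-isocrystal, since the family is smooth, projective and lifted ([Be], Théorème 5; [Ts], §4.1). The $\varphi_i$ act on the underlying convergent $F$-isocrystal, which is crystalline homology. On a smooth variety, the functor from overconvergent to convergent $F$-isocrystals is fully faithful ([Ke], Thm. 1.1). Thus the $\varphi_i$ are horizontal endomorphisms of $\mathscr H$ over $U^\dagger$.

The fibre product $U^\dagger\times_{\mathscr A}Y$ is finite over $U^\dagger$ and étale over $Y$. It is a smooth dagger affinoid of dimension $d$ over a finite extension of $O[1/p]$. Let $\mathrm{Fil}'\subset V'_{\mathbb C}$ be the Hodge filtration, and let
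$$\mathscr O\subset\operatorname{End}(V'_{\mathbb C})^t\times\operatorname{Gr}(V'_{\mathbb C})$$
be the Zariski closure of the $\operatorname{GL}(V'_{\mathbb C})$-orbit of $(\varphi,\mathrm{Fil}')$. Require that, in a basis of $\mathscr H$, the endomorphisms and the Hodge filtration give a point of $\mathscr O$. This defines a closed analytic subspace $\mathscr X'$ of the fibre product. The prime-to-$p$ quasi-isogeny $A'\to A'_h$ respects $\varphi$ and the Hodge filtrations. Hence each $y_h$ lifts to a point $z_h$ of one of the spaces $\mathscr X'$.

Suppose $\mathscr X'$ has dimension $d$ at $z_h$. Then it contains the formal neighbourhood of $z_h$, which is that of $y_h$ in $Y$. On this neighbourhood, the Gauss–Manin connection and the quasi-isogeny identify $\mathscr H$ with the constant bundle $V'_{\mathbb C}$, and $\varphi$ becomes constant. The Hodge filtration identifies the neighbourhood with the completion of $\mathbf S(\mathbb C)\cdot\mathrm{Fil}'$ at $\mathrm{Fil}'$. Indeed, this is an algebraic statement, and over $\mathbb C$ the map is the completion of the Borel embedding of $\mathcal D$. It follows that
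$$\{\varphi\}\times\mathbf S(\mathbb C)\cdot\mathrm{Fil}'\subset\mathscr O.$$

Over the orbit of $\varphi$, the variety $\mathscr O$ is a homogeneous bundle, whose fibre at $\varphi$ is the closure of $\operatorname{GL}_{\mathscr R}(V'_{\mathbb C})\cdot\mathrm{Fil}'$. Cut out a copy of $W_\sigma$ by means of $\sigma(\varepsilon)$ and a primitive idempotent of $\mathrm M_4(L)\otimes_{L,\sigma}\mathbb C$. On this copy, $\operatorname{GL}_{\mathscr R}(V'_{\mathbb C})$ acts through $Z_\xi$. By purity, $\mathbf S(\mathbb C)$ and $M(\mathbb C)$ have the same orbit through $\mathrm{Fil}$. This gives the conclusion of 3.1, contrary to our assumption.

So $\mathscr X'$ has dimension less than $d$ at every $z_h$. Take for $\mathscr X$ the disjoint union of those irreducible components of the spaces $\mathscr X'$ that contain some $z_h$. ∎

The next estimate is a $p$-adic form of the determinant method of Bombieri and Pila [BP].

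**3.4 Lemma.** *For monomials $f_1,\dots,f_N$ of degree $D\geq1$ in the $x_i$, and points $z_1,\dots,z_N\in\mathscr X(\mathbb C_p)$, we have*
$$\log\bigl|\det\bigl(f_i(z_j)\bigr)\bigr|\le CND-cN^{1+1/(d-1)}.$$

*Proof.* By Noether normalization ([GK], 1.4), the ring of $\mathscr X$ is a finite module over the ring of overconvergent series in variables $t_1,\dots,t_{d-1}$. Choose module generators $b_j$, and express $1$ and all products $x_ib_j$ in terms of them. The finitely many coefficients converge on a common polydisc of radius $R>1$. By induction on $D$, a monomial of degree $D$ has an expansion
$$\sum_{j,\alpha}c_{j,\alpha}\,t^\alpha b_j\qquad\text{with}\qquad|c_{j,\alpha}|\le C^DR^{-|\alpha|}.$$

Expand the determinant multilinearly. A non-zero term involves $N$ distinct pairs $(j,\alpha)$, and for these $\sum|\alpha|\ge cN^{1+1/(d-1)}-CN$. On $\mathscr X$ we have $|t_i|\le1$ and $|b_j|\le C$. The ultrametric inequality gives the estimate. ∎

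**3.5 End of the proof of Theorem 3.1.** Let $N$ be the dimension of the space of sections on $Y$ given by homogeneous polynomials of degree $D$. The image of $Y$ in $\mathbb P^m$ has dimension $d$, so $cD^d\le N\le CD^d$. By 2.5, there are monomials $f_1,\dots,f_N$ of degree $D$ and elements $h_1,\dots,h_N\in H$ with $\|h_j\|\le D^C$ such that
$$\Theta=\det\bigl(f_i(a_{h_j})\bigr)\ne0.$$
Here we have chosen algebraic homogeneous coordinates for the $a_{h_j}$.

There is an isogeny $A'\to A'_h$ of degree at most $\|h\|^C$. An isogeny raises the stable Faltings height by at most half the logarithm of its degree. On $\mathscr A(\bar{\mathbb Q})$, the Weil height is bounded above by a linear function of the Faltings height ([Fa], §§3–4; [Pa]). Hence $\operatorname{ht}(a_{h_j})\le C\log D$.

Put $k'=k(A[q])$, and let $k''/k'$ be a finite Galois extension containing the coordinates. For a place $v$ of $k''$, put $\theta_v=|\Theta|_v/\prod_j\|a_{h_j}\|_v^D$, where $\|\cdot\|_v$ is the maximum norm. With the usual normalized weights $n_v$, the product formula gives
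$$\sum_vn_v\log\theta_v=-D\sum_j\operatorname{ht}(a_{h_j})\ge-CND\log D.$$
We have $\theta_v\le1$ at finite places and $\theta_v\le N!$ at infinite places.

For $\gamma\in\Gamma_{k'}$ we have $\gamma(a_h)=a_{h'}$, where $h'=\rho_\ell(\gamma)h\rho_\ell(\gamma)^{-1}\in H$. Therefore 3.3 and 3.4 bound $\theta_v$ at *all* places above the fixed $p$-adic place of $k'$. These places have total weight at least $1/[k':\mathbb Q]$. Combining the bounds, we get $N^{1/(d-1)}\le CD\log D$. As $N\ge cD^d$, this is false for large $D$. ∎

## 4. Application to independence of $\ell$

**4.1** Fix $u\in\mathscr P$, and let $W$ be pure for $\mathfrak m$. Let $\Omega\subset X_{\mathbb R}$ be the set of weights of $W$, translated so that its barycentre is $0$, and let $\mathbb E$ be its span. Give $\mathbb E$ the Euclidean structure dual to the form $\xi\mapsto\sum_{\omega\in\Omega}\langle\omega,\xi\rangle^2$. None of this depends on a realization.

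For each $r$, the roots of $\mathfrak a(\mathfrak m,r)$ span $\mathbb E$, and the Weyl group acts by isometries. The simple ideals give an orthogonal decomposition $\mathbb E=\bigoplus_i\mathbb E_i$ with $\Omega=\prod_i\Omega_i$. The shortest non-zero elements of $\Omega_i-\Omega_i$ are exactly the short roots of the $i$-th ideal. Indeed, every root is such a difference, and every difference lies in the root lattice. (In a simply laced system all roots count as short.) We claim:

(∗) *A short root $\alpha$ of a simple ideal of $\mathfrak a(\mathfrak m,r')$ lies in one of the subspaces $\mathbb E_i$ defined by $r$.*

To see this, let $\alpha_1\ne0$ be the projection of $\alpha$ to some $\mathbb E_i$. It belongs to $\Omega-\Omega$. Let $\alpha_2$ be the projection of $\alpha_1$ to the summand for $r'$ that contains $\alpha$. Then $\alpha_2$ is a difference of weights of that summand, and $(\alpha_2,\alpha)=|\alpha_1|^2>0$. Hence $|\alpha|\le|\alpha_2|\le|\alpha_1|$, which forces $\alpha=\alpha_1$.

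**4.2 Theorem.** *For every simple factor $\mathfrak m$, every $\ell$ and every $\lambda\colon\bar{\mathbb Q}\to\bar{\mathbb Q}_\ell$, the Lie algebra $\mathfrak a(\mathfrak m,\lambda)$ is simple.*

*Proof.* By 1.4 we may assume that there is a constituent $W$ pure for $\mathfrak m$. Suppose $\mathfrak a(\mathfrak m,\lambda)$ is not simple. Choose $u\in\mathscr P$ with $p\ne\ell$. The Hodge cocharacter is non-trivial on some conjugate of $\mathfrak m$, so we can choose $\sigma$ with $0\ne\mathrm{Fil}\ne W_\sigma$.

*Case 1: $\mathfrak a(\mathfrak m,\sigma)$ is not simple.* The filtration is defined by a cocharacter of $G_\sigma$ with two weights on $W_\sigma$. This cocharacter is non-scalar on only one tensor factor, so some simple ideal of $\mathfrak a(\mathfrak m,\sigma)$ preserves $\mathrm{Fil}$. Let $\xi$ be the coroot of a short root of that ideal. By (∗), this root is orthogonal to all roots of some simple ideal of $\mathfrak a(\mathfrak m,\lambda)$. So Theorem 3.1 applies to $\xi$.

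The $\xi$-stable subspaces form a closed $Z_\xi$-stable set that contains $\mathrm{Fil}$. Hence every subspace in $M(\mathbb C)\cdot\mathrm{Fil}$ is $\xi$-stable. Equivalently, all $M(\mathbb C)$-conjugates of $d\xi$ preserve $\mathrm{Fil}$. Their projections to $\mathfrak m_\sigma$ span this simple Lie algebra. This contradicts the irreducibility of $W_\sigma$.

*Case 2: $\mathfrak a(\mathfrak m,\sigma)$ is simple.* By (∗), its short roots form a reducible root system. So it has type $\mathrm B_n$ with $n\ge2$, and by 1.1(b) the module $W_\sigma$ is the spin representation. Write $\pm e_1,\dots,\pm e_n$ for the short roots. Each subspace $\mathbb E_i$ defined by $\lambda$ is spanned by some of the $e_j$.

If $n=2$, then $\mathfrak a(\mathfrak m,\lambda)=\mathfrak{sl}_2\times\mathfrak{sl}_2$ preserves a symmetric form, whereas the spin representation of $\mathrm B_2$ is symplectic. This contradicts 1.5.

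If $n\ge3$, we may assume that $e_1$ and $e_2$ are orthogonal to the $\mathbb E_i$ of smallest dimension. Their coroots $\xi_1,\xi_2$ have weights $\pm1$ on $W_\sigma$; let $W_j^\pm$ be the eigenspaces of $\xi_j$. Theorem 3.1 applies to $\xi=\xi_1+3\xi_2$, and $Z_\xi$ preserves all four spaces $W_j^\pm$. On the Grassmannian of half-dimensional subspaces $\Lambda\subset W_\sigma$, define
$$P_j(\Lambda)=\det(\Lambda\to W_\sigma/W_j^+)\cdot\det(\Lambda\to W_\sigma/W_j^-)\qquad(j=1,2).$$
These are $Z_\xi$-invariant sections of the line bundle $(\det\Lambda)^{-2}\otimes\det W_\sigma$.

A cocharacter with two weights on the spin representation is, modulo the centre, conjugate to a multiple of $\xi_1$. Thus $\mathrm{Fil}$ is half-dimensional, and $G_\sigma\cdot\mathrm{Fil}$ contains $W_1^+$ and $W_2^+$. Some non-trivial combination $c_1P_1+c_2P_2$ vanishes at $\mathrm{Fil}$. By 3.1 it vanishes on $M(\mathbb C)\cdot\mathrm{Fil}$, which contains $G_\sigma\cdot\mathrm{Fil}$.

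Let $x$ be a root vector for $-e_1$, and put $\Lambda=\exp(x)W_1^+$. This is the graph of an isomorphism $W_1^+\to W_1^-$, so $P_1(\Lambda)\ne0$. As $x$ commutes with $\xi_2$, the space $\Lambda$ meets $W_2^+$ non-trivially, so $P_2(\Lambda)=0$. Therefore $c_1=0$. By symmetry $c_2=0$, a contradiction. ∎

**4.3 Remark.** For an abelian fourfold with $M=\operatorname{GSp}_8$, the theorem excludes $\ell$-adic monodromy of Mumford's type $\mathrm A_1^3$. It does not prove the Mumford–Tate conjecture in general, since $\mathfrak a(\mathfrak m,\lambda)$ could still be a proper simple subalgebra of $\mathfrak m_\lambda$.

**4.4 Proposition.** *Suppose $A$ is saturated, and let $u\in\mathscr P$. Then the roots $\Phi_r\subset X$ and their coroots do not depend on the realization $r$. The resulting root datum is stable under $\Gamma_{\mathbb Q}$.*

*Proof.* Every simple ideal of $\operatorname{Lie}(G_r)$ projects non-trivially to some $\mathfrak m_r$. So $\Phi_r$ is the union of the root systems of the $\mathfrak a(\mathfrak m,r)$. Fix $\mathfrak m$ and a pure constituent $W$. By 4.2 these algebras are simple; for $r=\sigma$, use 4.2 with $\ell=p$ together with 1.3. By 4.1 they all have the same set $\Phi^s$ of short roots.

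If $\Phi^s$ is reducible, they all have type $\mathrm B_n$, and the long roots are the sums of two orthogonal short roots. Suppose $\Phi^s$ is irreducible. By 1.1(b), each root system either equals $\Phi^s$, or has type $\mathrm C_n$ with $\Omega=\{\pm e_i\}$ and set of long roots $2\Omega$. If both cases occurred, $W$ would be the standard representation of $\mathfrak{so}_{2n}$ in one realization and of $\mathfrak{sp}_{2n}$ in another. Lemma 1.5 excludes this. Thus $\Phi=\Phi_r$ is independent of $r$.

The space $X_{\mathbb Q}$ is spanned by $\Phi$ and the determinant characters of the constituents. A coroot vanishes on the latter, and its values on $\Phi$ are determined by the root system. So the coroots are also independent of $r$. Finally, replacing $r$ by $r\circ\gamma$, for $\gamma\in\Gamma_{\mathbb Q}$, transports the root datum by $\gamma^{-1}$. This gives the last assertion. ∎

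**4.5 Proof of Theorem B.** After enlarging $k$, write $A$ as a factor of a saturated $A^+$ with the same adjoint Mumford–Tate group, and choose $u\in\mathscr P$ for $A^+$. Each $G_r(A)$ is a quotient of $G_r(A^+)$ by a central subgroup. Its root datum is obtained by restricting that of 4.4 to the subgroup of $X$ generated by the Frobenius eigenvalues of $A$. So this root datum, too, is independent of $r$ and Galois-stable.

The Galois action, taken modulo the Weyl group, defines a quasi-split group $G$ over $\mathbb Q$. The groups $G_\ell$ for $\ell\ne p$, and the group $G_{\rm cr}$, each have a maximal torus with this root datum and this local Galois action. They are therefore inner forms of the corresponding localizations of $G$. The same then holds for $G_p$.

Take for $U$ the representation whose weights, with multiplicities, are the Frobenius eigenvalues of $A_u$. This gives (ii). For almost all $\ell$, the group $G_\ell$ is quasi-split by 1.1(d), and hence isomorphic to $G_{\mathbb Q_\ell}$. ∎

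## 5. A reciprocity law

**5.1** In this section $A$ is saturated. With $N_0$ as in 1.1(d), put $b=N_0!$. Let $G_\ell^{\rm sc}$ be the simply connected cover of the derived group of $G_\ell$, and let $R_\ell$ be the connected centre of $G_\ell$. The isogeny
$$G_\ell^{\rm sc}\times R_\ell\longrightarrow G_\ell,\qquad(g,z)\longmapsto g z^b,\tag{5.1.1}$$
has a finite central kernel $C_\ell$. It gives a continuous boundary homomorphism
$$\partial_\ell\colon G_\ell(\mathbb Q_\ell)\longrightarrow H^1(\mathbb Q_\ell,C_\ell).$$

For $u\in\mathscr P$, let $Q^\vee\subset X_*(T)$ be the coroot lattice provided by 4.4, and put
$$P_u=X_*(T)\big/\bigl(Q^\vee\oplus b\,\Phi^\perp\bigr).$$
This is a finite $\Gamma_{\mathbb Q}$-module. For $\ell\ne p$, it is the cokernel of (5.1.1) on algebraic fundamental groups. Its restriction to a decomposition group at $\ell$ therefore depends only on $G_\ell$. It follows that one multiple $n$ of $b$ kills all the $P_u$, and, by Chebotarev's theorem, that all the $P_u$ have the same splitting field. Choose a Galois number field $E$ that contains this field, $k$ and $\mu_n$.

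Let $\beta_u\in H^1(\mathbb Q,P_u\otimes\mu_n)$ be the image of the Kummer class of $\pi\in T(\mathbb Q)$, which lies in $H^1(\mathbb Q,X_*(T)\otimes\mu_n)$. Multiplication by $n$ on $T_{\mathbb Q_\ell}$ factors through the restriction of (5.1.1) above $T_{\mathbb Q_\ell}$. This identifies $C_\ell$ with $P_u\otimes\mu_n$, and shows that $\partial_\ell$ is induced on $T(\mathbb Q_\ell)$ by the Kummer map. In particular,
$$\operatorname{loc}_\ell(\beta_u)=\partial_\ell\rho_\ell(\operatorname{Frob}_u)\qquad\text{for all }\ell\ne p.\tag{5.1.2}$$

**5.2** Let $I$ be the free abelian group on $\operatorname{Hom}(k,\bar{\mathbb Q})$. An element $x\in k^*$ has a Kummer class
$$\kappa(x)\in H^1(\mathbb Q,I\otimes\mu_n)=k^*/k^{*n}.$$
We write $\kappa_\ell$ for Kummer classes over $\mathbb Q_\ell$. Call $x$ *admissible* if it generates a prime ideal $u\in\mathscr P$ whose residue characteristic $p$ is unramified in $E$.

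**5.3 Theorem.** *Let $x$ be admissible and $u=(x)$. There is a $\Gamma_{\mathbb Q}$-equivariant homomorphism $m_x\colon I\to P_u$ such that:*

*(i) $\partial_\ell\rho_\ell(\operatorname{Frob}_u)=m_{x*}\kappa_\ell(x)$ for every $\ell\ne p$ that is unramified in $E$;*

*(ii) $m_x(\tau+\iota\tau)$ is the class of $w$, for every $\tau\colon k\to\bar{\mathbb Q}$ and every complex conjugation $\iota$.*

*Proof.* Unipotent elements lift through (5.1.1). Since $A$ is semistable, the abelian character $\partial_\ell\circ\rho_\ell$ is therefore unramified outside $\ell$. It is killed by $n$, and $k$ has no real places. By Artin reciprocity and (5.1.2), we obtain for $\ell\ne p$:
$$\kappa_\ell(x)=0\quad\Longrightarrow\quad\operatorname{loc}_\ell(\beta_u)=0.\tag{5.3.1}$$

Choose cocycles $\kappa$ and $\beta$ that represent $\kappa(x)$ and $\beta_u$. On $\Gamma_E$ they are $\Gamma_{\mathbb Q}$-equivariant homomorphisms. Because $k_u=\mathbb Q_p$ and $p$ is unramified in $E$, each prime of $E$ above $p$ divides exactly one conjugate $\tau(x)$, and does so with multiplicity one. So the $\tau(x)$ are independent modulo $n$-th powers in $E$. By Kummer theory,
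$$\kappa\colon\Gamma_E\longrightarrow I\otimes\mu_n\quad\text{is surjective.}\tag{5.3.2}$$

Suppose $\gamma\in\Gamma_{\mathbb Q}$ satisfies $\kappa(\gamma)=0$. Take a Galois number field containing $E$ through whose Galois group both cocycles factor. Choose a prime $\ell\ne p$, unramified in this field, with Frobenius element $\gamma$. Then $\kappa_\ell(x)=0$, so (5.3.1) yields
$$\kappa(\gamma)=0\quad\Longrightarrow\quad\beta(\gamma)\in(\gamma-1)(P_u\otimes\mu_n).\tag{5.3.3}$$

In particular, $\beta$ vanishes on the kernel of (5.3.2). Hence there is a unique homomorphism $m_x\colon I\to P_u$ with $\beta=(m_x\otimes1)\circ\kappa$ on $\Gamma_E$, and it is equivariant.

The cocycle $\beta'=\beta-(m_x\otimes1)\circ\kappa$ factors through $\operatorname{Gal}(E/\mathbb Q)$. By (5.3.2), every element of this group has a lift $\gamma$ with $\kappa(\gamma)=0$. By (5.3.3), $\beta'$ is then a coboundary on every cyclic subgroup. Decomposition groups at unramified primes are cyclic, so (i) follows from (5.1.2).

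The multiplier induces a homomorphism $\nu\colon P_u\to\mathbb Z/b$. It sends $\beta_u$ to the Kummer class modulo $b$ of $\nu(\pi)=p$. As $k$ is totally imaginary, $p=\operatorname{Norm}_{k/\mathbb Q}(x)$. So this class is also the image of $\kappa(x)$ under the sum map $I\to\mathbb Z/b$. Restricting to $\Gamma_E$ and using (5.3.2), we find $\nu(m_x(\tau))=1$ for every $\tau$. Since $bw=0$ in $P_u$, formula (1.3.1) gives (ii). ∎

## 6. Application to homotheties

We keep the notation and assumptions of Section 5.

**6.1 Lemma.** *For almost all $\ell$, the image of $\rho_\ell$ contains $\mathscr G_\ell(\mathbb Z_\ell)\cap\operatorname{Ker}(\partial_\ell)$.*

*Proof.* Take $\ell>N_0$ as in 1.1(d). Then (5.1.1) extends to a finite morphism $\mathscr G_\ell^{\rm sc}\times\mathscr R_\ell\to\mathscr G_\ell$ of reductive groups over $\mathbb Z_\ell$. An element of $\mathscr G_\ell(\mathbb Z_\ell)$ killed by $\partial_\ell$ lifts to a $\mathbb Q_\ell$-point $(g,z)$. By finiteness, this point is integral.

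The index of $\operatorname{Im}(\rho_\ell)$ is at most $N_0$, so $z^b\in\operatorname{Im}(\rho_\ell)$. As $\ell>N_0$, the image also contains every pro-$\ell$ subgroup of $\mathscr G_\ell(\mathbb Z_\ell)$. By Steinberg's theorem, $\mathscr G^{\rm sc}_\ell(\mathbb F_\ell)$ is generated by unipotent elements, so $\mathscr G_\ell^{\rm sc}(\mathbb Z_\ell)$ is generated by pro-$\ell$ subgroups. Hence the image of $g$ also lies in $\operatorname{Im}(\rho_\ell)$. ∎

**6.2 Proposition.** *For almost all $\ell$, the image of $\rho_\ell$ contains $\mathbb Z_\ell^*\cdot\mathrm{id}$.*

*Proof.* Let $J$ be the largest quotient of $I/nI$ in which the elements $\tau+\iota\tau$, for all $\tau$ and $\iota$, have a common image $w_J$. It is a $\operatorname{Gal}(E/\mathbb Q)$-module, and $w_J$ is invariant. By 5.3(ii), every $m_x$ factors through $J$ and sends $w_J$ to $w$.

Let $\ell\nmid n$ be unramified in $E$ and as in 6.1, and let $y\in\mathbb Z_\ell^*$. For a finite unramified Galois module, the unramified cohomology $H^1_{\rm ur}$ is the group of Frobenius coinvariants, so it is right exact. Together with Kummer theory, this shows that both maps
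$$(\mathcal O_k/\ell)^*\longrightarrow H^1_{\rm ur}(\mathbb Q_\ell,I\otimes\mu_n)\longrightarrow H^1_{\rm ur}(\mathbb Q_\ell,J\otimes\mu_n)$$
are surjective. Choose $x_0\in(\mathcal O_k/\ell)^*$ that maps to $w_{J*}\kappa_\ell(y)$.

The primes in a given ray class have positive density, and $\mathscr P$ has density $1$. So there is an admissible $x\equiv x_0\bmod\ell$. With $u=(x)$, Theorem 5.3 gives
$$\partial_\ell\rho_\ell(\operatorname{Frob}_u)=m_{x*}\kappa_\ell(x)=w_*\kappa_\ell(y)=\partial_\ell(y\cdot\mathrm{id}).$$
Both $\rho_\ell(\operatorname{Frob}_u)$ and $y\cdot\mathrm{id}$ belong to $\mathscr G_\ell(\mathbb Z_\ell)$. By 6.1 their quotient lies in $\operatorname{Im}(\rho_\ell)$. Hence so does $y\cdot\mathrm{id}$. ∎

**6.3 Proof of Theorem A.** If $k$ is finitely generated, spread $A$ out over a normal $\mathbb Q$-variety and specialize at a closed point. The Galois image of the specialization is a subgroup of $\operatorname{Im}(\rho)$. So we may assume that $k$ is a number field.

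The assertion over a finite extension of $k$ implies it over $k$, and the assertion for a product implies it for each factor. By 1.4, we may thus assume that $A$ is saturated and that the conventions of 1.1 hold. By Serre's independence theorem [Se2], after a further finite extension we also have
$$\operatorname{Im}(\rho)=\prod_\ell\operatorname{Im}(\rho_\ell).$$
By 1.1(a), each factor contains an open subgroup of $\mathbb Z_\ell^*\cdot\mathrm{id}$. By 6.2, almost all factors contain $\mathbb Z_\ell^*\cdot\mathrm{id}$ itself. Hence $\operatorname{Im}(\rho)$ contains an open subgroup of $\hat{\mathbb Z}^*\cdot\mathrm{id}$. ∎
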